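# Mean-shift contamination: the minimax rate in nearly linear time, and unknown covariance in time polynomial in the dimension

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

An adversary fixes $\mu,z_1,\dots,z_n\in\mathbb R^d$. Independently for each $i$, we observe $x_i\sim N(\mu,\Sigma)$ with probability $1-\alpha$, and $x_i\sim N(z_i,\Sigma)$ otherwise. Here $\alpha\le0.49$. The goal is to estimate $\mu$ to error $\epsilon$ in the Euclidean norm $|\cdot|$.

### Previous results

For $\Sigma=I$:

- Diakonikolas, Iakovidis, Kane and Pittas [1] use $\tilde O(d/\epsilon^{2+o(1)}+2^{O(1/\epsilon^2)})$ samples and $\mathrm{poly}(n,d)$ time. They ask for a nearly linear time algorithm, and for an efficient algorithm when $\Sigma$ is unknown.
- For $d=1$, Kotekal and Gao [2] found the minimax rate $n^{-1/2}+\alpha/\sqrt{\log(e+\alpha^2n)}$.
- Diakonikolas, Iakovidis, Kane and Liu [3] use $\tilde O_\alpha(d\,e^{O(\alpha^2/\epsilon^2)})$ samples and exponential time. For Gaussian noise, the sample bound of [4] is exponential in $d$.
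- The almost linear time algorithm of [6] handles Huber contamination, but guarantees only error $O(\alpha)$.

For unknown $\Sigma$, the best result I know is that of Diakonikolas, Gao, Iakovidis, Kane, Liu and Pittas [5]. It uses $2^{\mathrm{poly}(\log d/\epsilon)}$ samples and quasi-polynomial time.

### New results

Define
$$r(n,d,\alpha)=\sqrt{\frac dn}+\Big(\frac{\alpha^2d}{n}\Big)^{1/4}+\frac{\alpha}{\sqrt{\log(e+\alpha^2n)}}.$$

**Theorem 1.** Let $\Sigma=I$. There are absolute constants $C,c>0$ such that:

(a) There is an algorithm, given only the $n\ge Cd$ samples, that runs in time $nd\,\mathrm{polylog}(n)$ and has error at most $C\,r(n,d,\alpha)$ with probability $0.99$.

(b) For all $n,d,\alpha$, every estimator has error at least $c\,r(n,d,\alpha)$ with probability at least $1/3$ on some instance.

Hence the sample complexity for error $\epsilon\le1$ is
$$\Theta\Big(\frac d{\epsilon^2}+\frac{\alpha^2d}{\epsilon^4}+\frac{e^{\Theta(\alpha^2/\epsilon^2)}}{\epsilon^2}\Big).$$
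This answers the running-time question of [1], removes its hidden logarithmic factors, and gives the optimal dependence on $\alpha$.

The term $d/\epsilon^4$ is consistent with [1]. The $\tilde O$ there hides powers of $\log d$, and $d/\epsilon^4\le d\log^2d+2^{O(1/\epsilon^2)}$.

**Theorem 2.** Let $\Sigma\preceq I$ be unknown and let $\epsilon\in(0,1/2)$. There is an algorithm that uses $d^{O(1)}+2^{O(1/\epsilon^2)}$ samples and $d^{O(1)}+2^{\mathrm{poly}(1/\epsilon)}$ time, and has error at most $\epsilon$ with probability $0.99$.

This replaces the quasi-polynomial dependence on $d$ in [5] by a polynomial whose degree does not depend on $\epsilon$. By Theorem 1(b), the sample size is optimal up to a polynomial. Some bound on the scale of $\Sigma$ is necessary for Euclidean error.

The exponents in both running times are large and unoptimized. I do not know whether the time in Theorem 2 can be reduced to $d^{O(1)}+2^{O(1/\epsilon^2)}$.

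### Ideas and credit

Removing suspicious samples normally destroys the Gaussian structure that makes consistent estimation possible. Both algorithms avoid this by deciding what to remove from a noisier copy of the data.

The proofs use the following earlier ideas:

- Gaussian reweighting and dimension halving [1].
- Fourier estimators and Fourier lower bounds [2, 3].
- The "filter or set aside" potential argument [6].
- Data fission [7] and Gaussian conditioning [8].
- Filtering up to breakdown point $1/2$ [9].
- The $(d/n)^{1/4}$ phenomenon for two-component mixtures [10].
- Extraction of a subspace from Hermite tensors [11].

**Conventions.** The symbols $C,c$ denote absolute constants that may change between lines. We write $\|\cdot\|$ for the operator norm and $P_F$ for the orthogonal projection onto $F$. Time counts real arithmetic operations, elementary functions and random draws. A $k\times k$ eigendecomposition costs $\mathrm{poly}(k)$. Standard concentration bounds are in [12].

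## 2. Common tools

Call a data set **$\alpha$-shifted** if $x_i=z_i+\xi_i$, where the centres $z_i$ are deterministic, the $\xi_i$ are i.i.d. $N(0,\Sigma)$, and $z_i=\mu$ outside a set $\mathcal O$ of size at most $\alpha n$. Write $\mathcal I$ for the complement of $\mathcal O$.

Condition on which samples are outliers. With probability $1-e^{-8}$, the data are $(\alpha+2/\sqrt n)$-shifted. We have $\alpha+2/\sqrt n\le0.491$ once $n\ge C$.

A *batch* is a uniformly random subset of the data. By Chernoff's bound, a batch of size $N$ from $\alpha$-shifted data is $1.01\alpha$-shifted except with probability $e^{-c\alpha N}$. Disjoint batches have independent noise. Note that $1.01\cdot0.491<0.496$.

**Lemma 3 (rough estimate).** Let $y_1,\dots,y_N\in\mathbb R^k$. Suppose that $|\mathcal I|\ge0.504N$ and $\sum_{i\in\mathcal I}(y_i-\mu)(y_i-\mu)^\top\preceq2NI$. In time $\mathrm{poly}(N,k)$ one can find $\nu$ with $|\nu-\mu|\le R_0$, where $R_0\ge1$ is an absolute constant.

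*Proof.* Put $\kappa=0.008$ and start with weights $w_i=1$. We maintain the invariant $w(\mathcal I)-w(\mathcal O)\ge\kappa N$.

Let $W$ be the total weight and let $\pi=w(\mathcal O)/W\le(1-\kappa)/2$. Let $\nu$ and $\nu_{\mathcal I}$ be the weighted means of all points and of $\mathcal I$. Let $(\lambda,v)$ be the top eigenpair of the weighted covariance. Considering the between-group variance gives $(1-\pi)|\nu_{\mathcal I}-\nu|^2\le\pi\lambda$. Also $|\nu_{\mathcal I}-\mu|^2\le2/\kappa$. So we may return $\nu$ if $\lambda\le4/\kappa^2$.

Otherwise put $\tau_i=(v\cdot(y_i-\nu))^2$. Then
$$W^{-1}\sum_{i\in\mathcal I}w_i\tau_i\le2/\kappa+\pi\lambda\le\lambda/2=(2W)^{-1}\sum_iw_i\tau_i.$$
Multiply each $w_i$ by $1-\tau_i/\tau_{\max}$, where the maximum is over points of positive weight. This preserves the invariant and sets one more weight to zero. ∎

**Lemma 4 (low dimension).** Let $0<\alpha\le0.491$ and $L\ge1$. Take $N\ge\alpha^{-2}ke^{CL}$ points in $\mathbb R^k$ that are $1.01\alpha$-shifted, with unknown $\Sigma\preceq I$ and $|\mu|\le R_0$. In time $NLe^{O(k)}$ one can estimate $\mu$ to error $32\alpha/\sqrt L$ with probability $1-e^{-10L}$.

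*Proof.* Let $\mathcal N$ consist of the normalizations of the nonzero integer vectors of length at most $3\sqrt k$. It has size $e^{O(k)}$. Rounding $2\sqrt k\,y/|y|$ to an integer vector shows that $|y|\le2\max_{v\in\mathcal N}v\cdot y$.

Use the frequencies $t_j=1.2^j/R_0$, $j\ge0$, stopping at the first $t_j\ge\sqrt L$. For $v\in\mathcal N$ let $\hat\phi_j=N^{-1}\sum_le^{it_jv\cdot x_l}$. Its mean is $\rho N^{-1}\sum_le^{it_jv\cdot z_l}$, where $\rho=e^{-t_j^2v^\top\Sigma v/2}\ge e^{-L}$. By Hoeffding's inequality, with the stated probability the deviation from the mean is at most $0.001\alpha e^{-L}$ for all $v$ and $j$.

Then $\rho^{-1}\hat\phi_je^{-it_jv\cdot\mu}$ lies in the disc with centre $1-1.01\alpha$ and radius $1.011\alpha$. So its argument has absolute value at most $\min(1.4,4\alpha)$. Set
$$y_{-1}=0,\qquad y_j=y_{j-1}+t_j^{-1}\operatorname{Arg}(\hat\phi_je^{-it_jy_{j-1}}).$$
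Since $1.2\cdot1.4+1.4<\pi$, induction shows that the phase never wraps and that $t_j|y_j-v\cdot\mu|\le\min(1.4,4\alpha)$. The last iterate $m_v$ therefore has error at most $\Delta=4\alpha/\sqrt L$.

Start from $y=(m_{e_1},\dots,m_{e_k})$, so that $|y-\mu|^2\le k\Delta^2$. While some $v\in\mathcal N$ has $|v\cdot y-m_v|>3\Delta$, add $(m_v-v\cdot y)v$ to $y$. Each step lowers $|y-\mu|^2$ by at least $3\Delta^2$. The process stops within $k$ steps, and then $|y-\mu|\le8\Delta$. ∎

## 3. Proof of Theorem 1(a)

**Proposition 5.** There is a constant $C_0$ with the following property. Let $0<\alpha\le0.491$, let $L\ge1$ be an integer, and suppose
$$\alpha^2n\ge C_0(L^2d+e^{C_0L}).\tag{1}$$
Given $\alpha$, $L$ and $\alpha$-shifted data with $\Sigma=I$, one can estimate $\mu$ to error $C\alpha/\sqrt L$ in time $nd\,\mathrm{polylog}(n)$, with probability $1-e^{-6L}$.

*Deduction of Theorem 1(a).* We use Lepski's method. Define $\alpha_L$ by equality in (1), and keep those $L$ with $\alpha_L\le0.491$. There is at least one, because $n\ge Cd$, and there are $O(\log n)$ in all. Raise the last $\alpha_L$ to $0.491$, which changes it by at most a constant factor.

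Run Proposition 5 for each pair $(\alpha_L,L)$, obtaining $\hat\mu_L$. The error bounds $\epsilon_L=C\alpha_L/\sqrt L$ increase with $L$. Return $\hat\mu_L$ for the least $L$ such that $|\hat\mu_L-\hat\mu_{L'}|\le2\epsilon_{L'}$ for all $L'\ge L$.

Let $L_*$ be least with $\alpha_{L_*}\ge\alpha+2/\sqrt n$. With probability $0.99$, all runs with $L\ge L_*$ succeed. The output then has error at most $3\epsilon_{L_*}$.

If $L_*=1$, this is $O(\sqrt{d/n})$. Otherwise $\alpha_{L_*}\asymp\alpha$, so
$$L_*\ge c\min\big(\sqrt{\alpha^2n/d},\ \log(e+\alpha^2n)\big).$$
In both cases $\epsilon_{L_*}\le C\,r(n,d,\alpha)$. ∎

The rest of this section proves Proposition 5. Put $\eta=\alpha/L$. The constant $C_0$ is chosen last.

### 3.1 Preliminaries

**Independent copies.** If $x\sim N(z,I)$ and $w\sim N(0,I)$ are independent, then $(x+w)/\sqrt2$ and $(x-w)/\sqrt2$ are independent $N(z/\sqrt2,I)$. Apply this three times. At the cost of a constant factor in the error, we may assume that we have eight independent copies of the data, all with the same centres.

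**Bias.** Suppose a set $S$ has inlier fraction at least $c$ and outlier fraction at most $C\alpha$. Let $\bar z_S$ be the mean of its centres. Cauchy–Schwarz gives
$$(v\cdot(\bar z_S-\mu))^2\le\frac{C\alpha}{|S|}\sum_{i\in S}(v\cdot(z_i-\mu))^2\le\frac{C\alpha}{|S|}\sum_{i\in S}(v\cdot z_i)^2.\tag{2}$$
The last step holds because a constant fraction of the $z_i$ equal $\mu$.

**Lemma 6.** Let $X=Z+G$ be an $s\times k$ matrix, with $Z$ fixed and $G$ standard Gaussian. For $t\ge1$, with probability $1-e^{-t}$, every unit vector $v$ satisfies
$$\Big||Xv|-\sqrt{|Zv|^2+s}\Big|\le C\sqrt{k+t}.$$

*Proof.* With this probability, for $u=C\sqrt{k+t}$, we have $\|G^\top G-sI\|\le u\sqrt s+u^2$ and $\|P_{\mathrm{col}(Z)}G\|\le u$. Put $a=|Xv|$ and $b=\sqrt{|Zv|^2+s}$. Then $|a^2-b^2|\le3ub+u^2$. Treating $b\ge u$ and $b<u$ separately gives $|a-b|\le4u$. ∎

Suppose the left side in Lemma 6 is at most $\zeta\sqrt N$, where $s\le N$ and $\zeta\le1/2$. Squaring gives
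$$\frac{|Zv|^2}{2N}-3\zeta\le\frac{|Xv|^2-s}{N}\le\frac{2|Zv|^2}{N}+3\zeta.\tag{3}$$

The next lemma lets us reuse one data matrix for many rounds without increasing the sample size. Write $X_S$ for the submatrix of rows in $S$.

**Lemma 7.** Let $X=Z+G$ be $n\times d$, as above. Suppose a procedure, whose other inputs are independent of $G$, makes at most $d$ adaptive queries of the form $Xv$ or $X^\top a$. It outputs $S\subseteq[n]$ and an orthogonal projection $P$ that annihilates every queried $v$. With probability $1-e^{-d}$, every unit $v\in\operatorname{range}P$ satisfies
$$\Big||X_Sv|-\sqrt{|Z_Sv|^2+|S|}\Big|\le C\sqrt d.$$

*Proof.* We may assume that the queries of each type are orthonormal. Let $H\subseteq\mathbb R^d$ and $J\subseteq\mathbb R^n$ be their current spans. By induction on the queries, $P_{J^\perp}GP_{H^\perp}$ is standard Gaussian on $J^\perp\otimes H^\perp$, conditionally on the transcript.

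In particular, for a new query $a$, the vector $P_{H^\perp}G^\top a$ is conditionally standard Gaussian on $H^\perp$. Add an independent standard Gaussian vector on $H$, and call the sum $g_a$. The vectors $g_a$ are i.i.d. $N(0,I_d)$, and $PG^\top a=Pg_a$. Hence at the end $\|P_JGP\|\le C\sqrt d$.

Take a fresh standard Gaussian matrix $G'$ and put $\tilde G=G'+P_{J^\perp}(G-G')P$. Conditionally on the transcript, $\tilde G$ is standard Gaussian, and
$$\|(G-\tilde G)P\|=\|P_J(G-G')P\|\le C\sqrt d.$$
Now apply Lemma 6 to $Z_S+\tilde G_S$. For large $C$, each of the three bounds used fails with probability at most $e^{-d}/3$. ∎

### 3.2 Reduction to polylogarithmic dimension

Put $\Lambda=\log n\ge L$, $m=\lceil C_1\Lambda\rceil^3$ and $q=2m^{10}$, where $C_1$ is a large constant. If $d\le q$, skip this stage and take $P=0$. Assume from now on that $d>q$.

Use one copy of the data for initialization. Keep the set $S$ of points within $C\sqrt\Lambda$ of the coordinatewise median in $\ell_\infty$, and translate that median to the origin. With probability $1-1/n$, we have $\mathcal I\subseteq S$ and $|z_i|^2\le Cd\Lambda$ for all $i\in S$.

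Let $X$ be the matrix of a second copy, and let $u_1,\dots,u_n$ be a third copy. The state of the algorithm is a pair $(S,P)$, with $P=I$ initially. Define
$$A=P\big(n^{-1}X_S^\top X_S-(1-2\alpha)I\big)P.$$
Repeat the following round $m^8$ times.

1. Draw a standard Gaussian $d\times m$ matrix $\Omega$. Compute $A^jP\Omega$ for $0\le j\le m$ by matrix–vector products.
2. Let $K$ be the span of all these columns. Let $F\subseteq K$ be the column span of $A^m\Omega$.
3. Put $\theta=m^{2/3}\|A^m\Omega\|^{1/m}/\alpha$.
4. Move to the state
$$S'=\{i\in S:|P_Fu_i|^2\le\dim F+\theta\},\qquad P'=P-P_K.$$

There are at most $q<d$ queries to $X$, and $\dim\ker P\le q$ throughout. The running time is $nd\,\mathrm{polylog}(n)$.

**The good event.** Write
$$M=n^{-1}PZ_S^\top Z_SP,\qquad c_S=|S|/n-1+2\alpha,\qquad\lambda=\|A\|.$$
There are fewer than $n$ rounds. By a union bound, all the estimates below hold in every round except with probability $O(1/n)$.

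Lemma 7, together with (1) and (3), gives
$$\tfrac12M+(c_S-\eta/2)P\preceq A\preceq2M+(c_S+\eta/2)P.\tag{4}$$
Lemma 6 gives $X_{\mathcal I}^\top X_{\mathcal I}\succeq(1-2\alpha)nI$.

Suppose inductively that $\mathcal I\subseteq S$. Then $c_S\in[\alpha,2\alpha]$, and (4) yields
$$A\succeq0,\qquad\lambda\ge\alpha/2,\qquad\|M\|\le2\lambda,\qquad|P\mu|^2\le4\lambda.$$

Let $e$ be a top unit eigenvector of $A$. Put $B=A^m/\|A^m\|_F$ and $\beta=\|B\|^2$. Gaussian concentration gives
$$\|\Omega\|\le2^m,\qquad\|B\Omega\|\le1+2\sqrt{m\beta},\qquad|\Omega^\top By|^2\ge m|By|^2/2$$
for all $y\in\{e,z_1,\dots,z_n\}$. Thus $\lambda\le\|A^m\Omega\|^{1/m}\le2\lambda$. Since $(B\Omega)^\top y=(B\Omega)^\top P_Fy$, these $y$ also satisfy
$$|P_Fy|^2\ge\frac{m|By|^2}{16(1+m\beta)}.\tag{5}$$

The spaces $F$ from different rounds are orthogonal, and the $u_i$ are read only through $P_Fu_i$. So $P_F(u_i-z_i)$ is conditionally standard Gaussian on $F$. Since $C\sqrt{m\Lambda}\le m^{2/3}/4\le\theta/2$, we get
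$$\big||P_Fu_i|^2-\dim F-|P_Fz_i|^2\big|\le\tfrac12|P_Fz_i|^2+\theta/2.$$
Inliers have $|P_F\mu|^2\le4\lambda\le\theta/3$, so they all survive. This completes the induction. Every survivor satisfies
$$|P_Fz_i|^2\le3\theta\le6m^{2/3}\lambda/\alpha.\tag{6}$$

**Progress.** Let $\Phi=\operatorname{tr}A^{2m+1}$, and use primes for the next state. We claim that
$$\|M\|>4\eta\quad\Longrightarrow\quad\Phi'\le(1-m^{-6}/32)\Phi.\tag{7}$$

Let $A^\circ$ be the matrix $A$ formed from $(S',P)$. Since $\mathcal I\subseteq S'$, we have $0\preceq A^\circ\preceq A$. Also $A'=P'A^\circ P'$. We use two inequalities for positive semidefinite matrices:
$$\operatorname{tr}(P'AP')^p\le\operatorname{tr}(P'A^p),\qquad\operatorname{tr}(A^\circ)^{p+1}\le\operatorname{tr}(A^pA^\circ).$$
Both follow by applying $(v^\top Av)^p\le v^\top A^pv$ in an eigenbasis of the matrix on the left.

*Case 1: $\beta\ge m^{-3}$.* By (5), $|P_Fe|^2\ge\beta/32$. Also $\lambda^{2m+1}\ge\beta\Phi$. Hence
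$$\Phi'\le\operatorname{tr}(P'A^{2m+1})\le\Phi-\lambda^{2m+1}|P_Fe|^2\le(1-\beta^2/32)\Phi.$$

*Case 2: $\beta<m^{-3}$.* Now $\|P_KB\|_F^2\le\beta\dim K\le2/m$. Inliers have $|B\mu|^2\le4\beta\lambda$. By (5) and (6), each of the at most $\alpha n$ surviving outliers has $|Bz_i|^2\le C\lambda m^{-1/3}/\alpha$. Since $P'B=B-P_KB$,
$$\operatorname{tr}(BM'B)\le\frac2n\sum_{i\in S'}|Bz_i|^2+2\|M\|\,\|P_KB\|_F^2\le C\lambda m^{-1/3}.$$
Applying (4) to the next state gives
$$\operatorname{tr}(BA^\circ B)\le\operatorname{tr}(BA'B)+2\lambda\|P_KB\|_F\le c_S+\eta/2+C\lambda m^{-1/3}.$$
Because $\|M\|>4\eta$, (4) gives $\lambda\ge c_S+3\eta/2$. Thus $c_S+\eta/2\le(1-\frac1{4L})\lambda$.

On the other hand, Hölder's inequality gives
$$\operatorname{tr}(BAB)\ge d^{-1/(2m+1)}\lambda\ge(1-m^{-1/3})\lambda.$$
Since $m^{1/3}\ge C_1L$, we conclude that
$$\frac{\Phi'}{\Phi}\le\frac{\operatorname{tr}(A^{2m}A^\circ)}{\operatorname{tr}A^{2m+1}}=\frac{\operatorname{tr}(BA^\circ B)}{\operatorname{tr}(BAB)}\le1-\frac1{8L}.$$
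This proves (7).

**Conclusion of this stage.** Initially $\Phi\le d(Cd\Lambda)^{2m+1}$. At all times $\Phi\ge(\alpha/2)^{2m+1}$, and $\alpha\ge n^{-1/2}$. So $\log\Phi$ can fall by at most $Cm\Lambda<m^2/32$.

By (7), some round has $\|M\|\le4\eta$. The norm of $M$ never increases, so the final state also has $\|M\|\le4\eta$.

Average a fourth copy over the final $S$, and apply $P$. By (2), this estimates $P\mu$ to error $C(\sqrt{\alpha\eta}+\sqrt{d/n})\le C\alpha/\sqrt L$.

### 3.3 Reduction to dimension $L$

It remains to estimate the component of $\mu$ in $\ker P$. Project two unused copies, now called $u_i$ and $x_i$, onto this space. Pad them with pure noise coordinates to dimension $2^JL$, with $J\ge0$ minimal. Write $k_j=2^jL$.

Each step below uses a new batch. First apply Lemma 3 to a batch of size $Ck_J$, and translate so that $|\mu|\le R_0$.

**Lemma 8.** Let $k$ be even, $|\mu|\le R_0$, $0<\gamma\le1/(2R_0^2)$ and $0<\tau\le\alpha$. Put $\rho=e^{-k\gamma^2/2}$. From a batch of $N\ge Ck/(\rho\tau^2)$ pairs $(u_i,x_i)$ in $\mathbb R^k$, one can find a subspace $W$ of dimension $k/2$ and an estimate of $P_{W^\perp}\mu$ with squared error at most
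$$C\Big(\frac{\alpha^2}{\gamma k}+\alpha\tau\Big).$$
The time is $N\,\mathrm{poly}(k)$, and the failure probability is at most $e^{-10k}$.

*Proof.* Put $w_i=\rho(1+\gamma)^{k/2}e^{-\gamma|u_i|^2/2}$. Include each $i$ in $S$ independently with probability $\min(1,w_i)$. Gaussian integration gives
$$\mathbb Ew_i=\rho e^{-\gamma|z_i|^2/(2+2\gamma)},\qquad
\mathbb Ew_i^2=\rho^2\Big(\frac{(1+\gamma)^2}{1+2\gamma}\Big)^{k/2}e^{-\gamma|z_i|^2/(1+2\gamma)}\le\mathbb Ew_i.$$
Since $w-w^2/4\le\min(1,w)\le w$, the inclusion probability lies between $\frac34\mathbb Ew_i$ and $\mathbb Ew_i$.

For an inlier this probability is at least $\rho/2$. For any $i$,
$$\mathbb E\exp\big(1_{i\in S}(1+\gamma|z_i|^2/4)\big)\le1+e\rho.$$
By Chernoff's bound and Markov's inequality, except with probability $Ce^{-c\alpha\rho N}$,
$$|S\cap\mathcal I|\ge\rho N/8,\qquad\sum_{i\in S\cap\mathcal O}(1+\gamma|z_i|^2/4)\le4\alpha\rho N.$$

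So (2) applies to $S$. Moreover, $M=Z_S^\top Z_S/|S|$ is the sum of a matrix of rank at most one and a positive semidefinite matrix of trace at most $C\alpha/\gamma$. Its $(k/2+1)$-st largest eigenvalue is therefore at most $C\alpha/(\gamma k)$.

The set $S$ is independent of the noise in the $x_i$. By Lemma 6 and (3), the matrix $\hat M=X_S^\top X_S/|S|-I$ satisfies $M/2-\tau I\preceq\hat M\preceq2M+\tau I$. Let $W$ be spanned by its top $k/2$ eigenvectors. Every unit $v\perp W$ then has $v^\top Mv\le C(\alpha/(\gamma k)+\tau)$.

Return $P_{W^\perp}\bar x_S$. The bound follows from (2) and $|\bar x_S-\bar z_S|^2\le Ck/|S|\le\alpha\tau$. ∎

Apply Lemma 8 in dimension $k_j$ for $j=J,\dots,1$, each time continuing inside $W$. Use the parameters
$$\gamma_j=\frac{2^{-3j/4}}{2R_0^2},\qquad\tau_j=\eta\max\big(2^{-j/4},2^{-(J-j)/4}\big).$$
The estimated components are orthogonal. Their total squared error is at most
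$$C\sum_j\big(\alpha^22^{-j/4}/L+\alpha\tau_j\big)\le C\alpha^2/L.$$
Finish by applying Lemma 4 in dimension $L$.

We now count samples.

- If $2^j\ge L^2$, then $\rho\ge e^{-1}$, and the batch has size at most $C\eta^{-2}k_J2^{-(J-j)/2}$. These sizes sum to at most $CL^2(d+L)/\alpha^2$.
- If $2^j<L^2$, then $\rho\ge e^{-L}$, $k_j\le L^3$ and $\tau_j^2\ge\eta^2/L$. These batches use $e^{O(L)}/\alpha^2$ samples in total.
- Lemma 4 uses $e^{O(L)}/\alpha^2$ samples and time.

By (1), all batches fit within the $n$ samples, and this stage takes time $nd\,\mathrm{polylog}(n)$. The failure probabilities of the two stages sum to at most $e^{-6L}$. This proves Proposition 5. ∎

## 4. Proof of Theorem 1(b)

It suffices to prove each term of $r$ separately. We may randomize $\mu$ and the outlier centres. We use Le Cam's bound: if two data distributions have total variation distance at most $1/3$ and their targets are always $\Delta$ apart, then under one of them the error is at least $\Delta/2$ with probability at least $1/3$.

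**First term.** Take every $z_i=\mu$, with $\mu\sim N(0,I/n)$. The posterior is Gaussian with covariance $I/(2n)$. So any ball of radius $c\sqrt{d/n}$ has posterior mass at most $1/2$.

**Second term.** Assume $\alpha^2n\ge d$, since otherwise the first term is larger. Put $s^4=d/(4\alpha^2n)\le1$, and let $\omega=\mathrm{Bernoulli}(\alpha)-\alpha$.

For $v\in\{\pm d^{-1/2}\}^d$, let $Q_v$ be the law of $s\omega v+N(0,I)$. This is an instance with target $-\alpha sv$. Compare it with $Q_0=N(0,I)$, which has target $0$.

Since $e^x\le1+x+x^2$ for $|x|\le1$,
$$\int\frac{dQ_v\,dQ_{v'}}{dQ_0}=\mathbb Ee^{s^2\omega\omega'\,v\cdot v'}\le1+\alpha^2s^4(v\cdot v')^2.$$
For independent uniform $v,v'$, the variable $\sqrt d\,v\cdot v'$ is 1-subgaussian. Therefore
$$1+\chi^2\big(\mathbb E_vQ_v^{\otimes n}\,\|\,Q_0^{\otimes n}\big)\le\mathbb Ee^{d(v\cdot v')^2/4}\le\sqrt2.$$
The total variation distance is below $1/3$, and the targets are $\alpha s=(\alpha^2d/(4n))^{1/4}$ apart.

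**Third term.** This is the bound of [2]; we include a short proof. It suffices to work in one coordinate.

Fix a real even Schwartz function $K$ whose Fourier transform takes values in $[0,1]$ and equals $1$ on $[-1,1]$. For $T\ge1$, put $K_T(x)=TK(Tx)e^{-x^2}$. Then $\|K_T'\|_1\le CT$. For $g\sim N(0,1)$ we have $e^{-x^2}=\mathbb Ee^{i\sqrt2gx}$, so
$$0\le1-\hat K_T(t)\le\Pr(|t+\sqrt2g|>T).$$

Put $a=c\alpha/T$ and $\sigma=K_T(\cdot-a)-K_T$. The positive and negative parts $\sigma_\pm$ have the same mass $b\le\alpha$. Let $\varphi$ be the standard normal density. Then
$$p_0=\frac{(\delta_0+\sigma_+)*\varphi}{1+b},\qquad p_1=\frac{(\delta_a+\sigma_-)*\varphi}{1+b}$$
are instances with targets $0$ and $a$.

Write $h=\varphi(\cdot-a)-\varphi$ and $f=(1+b)(p_1-p_0)=h-h*K_T$. Since $|\hat h(t)|\le a|t|e^{-t^2/2}$, Fourier inversion gives $|f|\le Cae^{-cT^2}$. Convolving the bounds $|h(x)|\le Cae^{-0.45x^2}$ and $|K_T(x)|\le CTe^{-x^2}$ gives $|f(x)|\le CaTe^{-0.3x^2}$.

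Apply the first bound to $|f|^{0.1}$ and the second to $|f|^{1.9}$. Since $p_0\ge\varphi/2$,
$$\chi^2(p_1\|p_0)\le2\int f^2/\varphi\le C\alpha^2e^{-cT^2}.$$
Taking $T^2=C\log(e+\alpha^2n)$ makes this at most $0.1/n$. The $n$-fold products are then within total variation distance $1/3$. ∎

## 5. Proof of Theorem 2

We filter the data until their Hermite tensors have bounded norm. The filtered data then have nearly Gaussian moments outside a subspace of dimension $\mathrm{poly}(1/\epsilon)$.

The main filter sees only a very noisy copy of the data. So in every direction the noise stays almost independent of the centres, and the centres also have nearly Gaussian moments. Half the centres equal $\mu$. We show that this forces $\mu$ to be small outside the subspace.

### 5.1 Tools

We use two standard results.

- **Carbery–Wright [13].** If $f$ is a polynomial of degree at most $p$ and $g$ is standard Gaussian, then $\Pr(|f(g)|<t\,\mathbb E|f(g)|)\le Cp\,t^{1/p}$.
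- **VC inequality.** Let $Y_1,\dots,Y_N$ be independent, let $0\le a_i\le1/N$ be fixed, and let $\mathcal C$ have VC dimension $V$. Symmetrization and Sauer's lemma give
$$\mathbb E\sup_{E\in\mathcal C}\Big|\sum_ia_i\big(1_E(Y_i)-\Pr(Y_i\in E)\big)\Big|\le C\sqrt{V\log N/N}.$$

**Lemma 9.** Given vectors $\phi_i$, weights $a_i\ge0$ of total mass at most $1$, and $B,\delta>0$, one can compute in polynomial time weights $0\le a'\le a$ such that:

1. $\sum a_i'\phi_i\phi_i^\top\preceq(B/\delta)I$.
2. If $0\le b\le a$ and $\sum b_i\phi_i\phi_i^\top\preceq BI$, then $\sum\min(a_i',b_i)\ge\sum b_i-\delta$.

*Proof.* Write $a_i'=\theta_ia_i$, starting from $\theta_i=1$. While property 1 fails, take a top unit eigenvector $v$, put $\tau_i=(v\cdot\phi_i)^2$, and multiply $\theta_i$ by $1-\tau_i/\tau_{\max}$. Here only points of positive weight are considered.

Each step sets one more weight to zero. It lowers $\sum\theta_ib_i$ by at most $B/\tau_{\max}$, and lowers $\sum\theta_ia_i$ by at least $B/(\delta\tau_{\max})$. So $\sum\theta_ib_i$ falls by at most $\delta$ in total. ∎

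For a symmetric matrix $S$, define symmetric tensors $H_j(y;S)$ by
$$e^{t\cdot y-t^\top St/2}=\sum_j\langle H_j(y;S),t^{\otimes j}\rangle/j!.$$
Let $\phi(y;S)=(H_j(y;S))_{j=1}^{14}\in\mathbb R^D$, where $D\le14d^{14}$. The generating function shows that
$$\langle H_j(y;S),v^{\otimes j}\rangle=H_j(v\cdot y;v^\top Sv),\qquad
\mathbb E_{\xi\sim N(0,\Gamma)}H_j(y+\xi;S)=H_j(y;S-\Gamma).\tag{8}$$

Suppose that $y\sim N(\mu,\Gamma)$, $|\mu|\le C$ and $\|\Gamma-S\|_F\le C$. Then
$$\mathbb E\,\phi(y;S)\phi(y;S)^\top\preceq C(1+\|\Gamma\|)^{14}I.\tag{9}$$
To see this, factor the generating function. This writes $H_j(y;S)$ as a linear combination, with bounded coefficients, of symmetrizations of $H_a(y-\mu;\Gamma)\otimes\mu^{\otimes b}\otimes(\Gamma-S)^{\otimes c}$. Now use Hermite orthogonality, in the form $\mathbb E\langle T,H_a(y-\mu;\Gamma)\rangle^2\le a!\,\|\Gamma\|^a\|T\|_F^2$.

### 5.2 The algorithm

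Put $\delta=c_0\epsilon^{84}$, where $c_0$ is a small constant. Use three batches of size $N=\lceil(d/\delta)^C\rceil$ and a fourth of size $e^{O(1/\epsilon^2)}$. We may assume that each is $(1.01\cdot0.491)$-shifted. The proof uses a bounded number of events, and each has failure probability below $10^{-4}$ when the constants are chosen suitably.

**Step 1: initialization.** Apply Lemma 3 to the first batch, and translate so that $|\mu|\le R_0$.

For an inlier $x$, the vector $xx^\top\in\mathbb R^{d^2}$ has mean $\Sigma+\mu\mu^\top$ and covariance at most $CI$. By Chebyshev's inequality applied entrywise, the same covariance bound holds empirically in the second batch. Apply Lemma 3 to these vectors after rescaling, and project the result onto $\{S:0\preceq S\preceq I\}$. This gives $\hat\Sigma$ with
$$0\preceq\hat\Sigma\preceq I,\qquad\|\hat\Sigma-\Sigma\|_F\le C.$$
Condition on the first two batches. Steps 2–4 use the third.

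**Step 2: filter a noisy copy.** Let $u_i=x_i+w_i/\delta$, with independent $w_i\sim N(0,I)$. Put
$$\phi_i=\phi(x_i;\hat\Sigma),\qquad\psi_i=\phi(u_i;\hat\Sigma+\delta^{-2}I).$$
By (9), Gaussian hypercontractivity and entrywise Chebyshev,
$$N^{-1}\sum_{i\in\mathcal I}\psi_i\psi_i^\top\preceq C\delta^{-28}I.$$
Apply Lemma 9 to the $\psi_i$, with initial weights $1/N$ and tolerance $0.002$. We obtain weights $a_i$, **depending only on the $u_i$**, with
$$\sum_{i\in\mathcal I}a_i\ge0.502,\qquad\sum_ia_i\psi_i\psi_i^\top\preceq B_1I,\qquad B_1=C\delta^{-28}.$$

**Step 3: trim the original data.** Put $B_2=B_1\delta^{-29}$. We claim that there are weights $0\le b^*\le a$ with
$$\sum_i(a_i-b_i^*)\le C\delta,\qquad\sum_ib_i^*\phi_i\phi_i^\top\preceq B_2I.$$

Fix $Q\succeq0$ of trace $1$. By (8) and Jensen's inequality, $\mathbb E[\psi_i^\top Q\psi_i\mid x_i]\ge\phi_i^\top Q\phi_i$. The quantity $\psi_i^\top Q\psi_i$ is a nonnegative polynomial of degree at most $28$ in $w_i$. So Carbery–Wright gives
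$$\Pr\big(\psi_i^\top Q\psi_i<\delta^{28}\phi_i^\top Q\phi_i\big)\le C\delta.$$
This inequality is linear in $Q$, so these events form a class of VC dimension at most $D^2$. Hence, simultaneously for all $Q$, at most $C\delta N$ indices satisfy it.

By Markov's inequality, the indices with $\psi_i^\top Q\psi_i>B_1/\delta$ have $a$-mass at most $\delta$. Thus, for each $Q$, deleting $a$-mass at most $C\delta$ leaves only indices with $\phi_i^\top Q\phi_i\le B_2$. The minimax theorem, applied to the bilinear form $\sum b_i\phi_i^\top Q\phi_i$, proves the claim.

Apply Lemma 9 to the $\phi_i$, with initial weights $a$ and tolerance $\delta$. We obtain $0\le b\le a$ with
$$\sum_i(a_i-b_i)\le C\delta,\qquad\sum_{i\in\mathcal I}b_i\ge\tfrac12,\qquad\sum_ib_i\phi_i\phi_i^\top\preceq(B_2/\delta)I.$$
Write $\mathbb E_b$ for the average under the normalized weights $b$.

**Step 4: find a subspace.** Put $T_j=\mathbb E_bH_j(x;\hat\Sigma)$ for $1\le j\le14$. The last bound gives $\sum_j\|T_j\|_F^2\le2B_2/\delta$.

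View each $T_j$ as a $d\times d^{j-1}$ matrix. Let $V$ be the span of all their left singular vectors with singular value above $\delta$. Then $\dim V\le2B_2/\delta^3=\mathrm{poly}(1/\epsilon)$. By (8), every unit $v\perp V$ satisfies
$$|\mathbb E_bH_j(v\cdot x;v^\top\hat\Sigma v)|\le\delta\qquad(1\le j\le14).\tag{10}$$

**Step 5: finish.** Project the fourth batch onto $V$. Apply Lemma 4 with $\alpha=0.491$ and $L=C/\epsilon^2$, and return the result. It estimates $P_V\mu$ to error $\epsilon$.

The sample size and running time are as stated in Theorem 2. It remains to prove that $|P_{V^\perp}\mu|\le\epsilon$. The total error is then at most $2\epsilon$, and we rescale $\epsilon$.

### 5.3 The filtered noise is almost independent of the centres

Write $\xi_i=\Sigma^{1/2}g_i$, with $g_i$ standard Gaussian. Put $\Gamma=\Sigma(\Sigma+\delta^{-2}I)^{-1}\preceq\delta^2I$.

Conditionally on all the $u_i$, the weights $a_i$ are fixed and the $g_i$ are independent with laws $N(e_i,I-\Gamma)$. The conditional means $e_i$ are i.i.d. $N(0,\Gamma)$. So with high probability $N^{-1}\sum_i|w\cdot e_i|\le2\delta$ for every unit $w$.

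Let $F$ be the standard normal distribution function. For unit $w$,
$$|\Pr(w\cdot g_i\le t'\mid u_i)-F(t')|\le C(|w\cdot e_i|+\delta^2).$$
Apply the VC inequality conditionally on the $u_i$, to intersections of two halfspaces. Simultaneously for all unit $v,w$ and all $t,t'$,
$$\Big|\sum_ia_i\,1[v\cdot z_i\le t]\,\big(1[w\cdot g_i\le t']-F(t')\big)\Big|\le C\delta.\tag{11}$$
The same bound holds for the normalized weights $b$, because Step 3 removed only $O(\delta)$ mass.

Entrywise Chebyshev also gives $N^{-1}\sum_i(v\cdot\xi_i)^{14}\le C$ for all unit $v$.

### 5.4 The mean is small outside $V$

Fix a unit $v\perp V$. Let $\pi$ be the law of $(\zeta,\xi)=(v\cdot z_i,v\cdot\xi_i)$ under the normalized weights $b$. Let $\pi'$ have the same first marginal, with $\xi\sim N(0,v^\top\Sigma v)$ independent of $\zeta$. By (11), the distribution functions of $\pi$ and $\pi'$ differ by at most $C\delta$.

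By (10) and $\hat\Sigma\preceq I$, we have $\mathbb E_\pi(\zeta+\xi)^{14}\le C$. Also $\mathbb E_\pi\xi^{14}\le C$. So both coordinates have bounded fourteenth moments under both laws.

Consider a mixed moment of total degree at most $12$, and clip both coordinates to $[-R,R]$. Under either law, this changes the moment by at most $CR^{-2}$. By integration by parts, the two clipped moments differ by at most $CR^{12}\delta$. Taking $R=\delta^{-1/14}$ shows that the original moments differ by at most $C\delta^{1/7}$.

Put $\tau=v^\top(\hat\Sigma-\Sigma)v$. Combining this comparison with (8) and (10) gives
$$|\mathbb E_bH_j(\zeta;\tau)|\le C\delta^{1/7}\qquad(1\le j\le12).\tag{12}$$

Suppose that $|v\cdot\mu|>\epsilon$. The variable $\zeta$ equals $v\cdot\mu$ with probability at least $1/2$. Since $H_2(\zeta;\tau)=\zeta^2-\tau$, (12) gives $\tau\ge\epsilon^2/4$.

Put $Y=\zeta/\sqrt\tau$, and let $h_j$ be the orthonormal Hermite polynomials. Then
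$$|\mathbb Eh_j(Y)|\le C\delta^{1/7}\epsilon^{-12}=Cc_0^{1/7}\qquad(1\le j\le12).$$
Moreover, $Y$ has an atom of mass at least $1/2$ at some point $y_0$.

We finish with the classical Christoffel bound. Let $K(y)=\sum_{j=0}^6h_j(y)^2$. The Hermite recurrences give $K'(y)=2y(h_1^2+h_3^2+h_5^2)$. Hence $K(y)\ge K(0)=35/16$ for all $y$. Define
$$p(y)=K(y_0)^{-1/2}\sum_{j=0}^6h_j(y_0)h_j(y).$$
The Hermite expansion of $p^2$ has degree at most $12$, constant term $1$, and coefficients bounded by an absolute constant. Also $p(y_0)^2=K(y_0)$. Therefore
$$\frac{35}{32}\le\frac{K(y_0)}2\le\mathbb Ep(Y)^2\le1+Cc_0^{1/7}.$$
This is impossible when $c_0$ is small. So $|v\cdot\mu|\le\epsilon$ for every unit $v\perp V$, which proves Theorem 2. ∎
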